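# The exact strength of Fraïssé's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freund, Kowalik and Manca characterized a theory of partial impredicativity by the well-ordering principle for $X\mapsto\psi(\Gamma_{\Omega+X})$. This gives an upper bound on the strength of Fraïssé's conjecture. We prove the sharp form of their theorem. The strictly weaker principle for $X\mapsto\psi(\varphi_{\Omega+X}0)$ also characterizes a form of partial impredicativity, and it is *equivalent* to Fraïssé's conjecture over $\mathsf{RCA}_0$. In particular, Fraïssé's conjecture is not provable in $\mathsf{ATR}_0$, or even from full bar induction.

## 1. Introduction

Fraïssé's conjecture (FRA), proved by Laver [La], says that every sequence $L_0,L_1,\dots$ of countable linear orders has $i<j$ such that $L_i$ embeds into $L_j$. Its strength has been a long-standing problem in reverse mathematics, and it has been conjectured to be equivalent to $\mathsf{ATR}_0$.

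### Previous results

- The best lower bound was Shore's theorem that FRA implies $\mathsf{ATR}_0$ [Sh]. This holds over $\mathsf{RCA}_0$ by [FM].
- Montalbán [M2] proved FRA in $\Pi^1_1\text{-}\mathsf{CA}_0$.
- Freund [F] lowered this bound to $\Pi^1_1\text{-}\mathsf{CA}_0^\Gamma$. This theory says that every set $Z$ lies in an $\omega$-model of $\mathsf{ATR}_0$ with $\Pi^1_1$-comprehension for the single parameter $Z$.
- Freund, Kowalik and Manca [FKM, Theorem 1.2] proved that $\Pi^1_1\text{-}\mathsf{CA}_0^\Gamma$ is equivalent, over $\mathsf{ACA}_0$, to the well-foundedness of $\psi(\Gamma_{\Omega+X})$ for all well-orders $X$.

### New results

We lower both sides of the last equivalence to the point where they are equivalent to FRA itself.

For linear orders $P,Q$, let $P\cdot Q$ consist of $Q$ copies of $P$, that is, of the pairs $(q,p)$ in lexicographic order. A *cut* of a linear order $L$ is an initial segment $I$ such that $L\setminus I$ has no least element; $I=L$ is allowed. A well-founded cut is thus the well-founded part of $L$. A *jump hierarchy along $P$ over $Z$* is a family $(H_c)_{c\in P}$ with
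$$H_c=(Z\oplus H_{<c})',\qquad H_{<c}=\{\langle d,n\rangle: d<c,\ n\in H_d\}.$$
Here $P$ need not be well-founded.

A function $f:[\mathbb N]^{<\omega}\to k$ is *eventually constant* if its values on the initial segments of each infinite $Y\subseteq\mathbb N$ reach a limit $\bar f(Y)$. Put $Y^-=Y\setminus\{\min Y\}$. The order $\psi(\varphi_{\Omega+X}0)$ is defined in Section 2.

**Theorem 1.** The following are equivalent over $\mathsf{ACA}_0$. In (Mod) and (Jump), $Z$ ranges over sets, $L$ over linear orders with a least element, and $\alpha$ over well-orders.

- **(FRA)** Fraïssé's conjecture.
- **(WOP)** $\psi(\varphi_{\Omega+X}0)$ is well-founded for every well-order $X$.
- **(Mod)** Any $Z,L,\alpha$ lie in an $\omega$-model of $\mathsf{ACA}_0$ that satisfies: $L$ has a well-founded cut $I$, and there is a jump hierarchy along $\omega\cdot I\cdot\alpha$ over every set.
- **(Jump)** For all $Z,L,\alpha$ there are a cut $I$ of $L$ and a jump hierarchy along $I\cdot\alpha$ over $Z$.
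- **(Ram)** For every finite $k$ and eventually constant $f:[\mathbb N]^{<\omega}\to k$, there is an infinite $W$ such that $\bar f$ is constant on the cofinite subsets of $W$.
- **(Bqo)** For every eventually constant $f:[\mathbb N]^{<\omega}\to3$ there is an infinite $Y$ with $\bar f(Y)=\bar f(Y^-)$.

The equivalence of (FRA) and (WOP) holds over $\mathsf{RCA}_0$.

Statement (Bqo) says that the three-element antichain is a $\Delta^0_2$-better-quasi-order [M2]. Statement (Ram) is the cofinite $\Delta^0_2$-Ramsey theorem of [F], for finitely many colours.

**Corollary 2.**

(a) FRA implies Towsner's transfinite leftmost path principle. Hence it implies that every set lies in an $\omega$-model of the bar induction theory $\Pi^1_\infty\text{-}\mathsf{TI}_0$. It is not provable in that theory, and in particular not in $\mathsf{ATR}_0$.

(b) $\Pi^1_1\text{-}\mathsf{CA}^\Gamma_0$ proves that every set lies in an $\omega$-model of $\mathsf{ACA}_0+\mathrm{FRA}$. Hence (WOP) is strictly weaker than the principle of [FKM].

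The proof uses an auxiliary statement (Ker), defined in Section 4. We show
$$\mathrm{FRA}\Rightarrow\mathrm{Bqo}\Rightarrow\mathrm{Ker}\Rightarrow\mathrm{Jump}\Rightarrow\mathrm{Mod}\Rightarrow\mathrm{Ram}\Rightarrow\mathrm{Bqo}
\quad\text{and}\quad
\mathrm{Mod}\Rightarrow\mathrm{WOP}\Rightarrow\mathrm{Ker}.$$
Montalbán's theorem then leads back from (Bqo) to (FRA).

## 2. Preliminaries

We work in $\mathsf{ACA}_0$ unless stated otherwise. An $\omega$-model of $\mathsf{ACA}_0$ is a countable coded Turing ideal closed under the jump. We write $s\sqsubset t$ for "proper initial segment", and $Y^{-k}$ for $Y$ without its first $k$ elements. The order $\omega^Q$ consists of the formal sums $\omega^{q_1}+\dots+\omega^{q_n}$ with $q_1\ge\dots\ge q_n$ in $Q$, ordered lexicographically.

### The notation system

For a linear order $Q$, let $V(Q)$ be the usual system of fixed-point-free Veblen terms. Its elements are the finite, possibly empty, weakly decreasing sums of terms $\varphi_q(x)$ with $q\in Q$ and $x\in V(Q)$. Sums are compared lexicographically, and
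$$\varphi_p(x)<\varphi_q(y)\iff
\begin{cases}x<\varphi_q(y)&\text{if }p<q,\\ x<y&\text{if }p=q,\\ \varphi_p(x)\le y&\text{if }p>q.\end{cases}\tag{1}$$
This is a linear order with the usual ordinal addition. The terms below $\varphi_q(y)$ are closed under addition. If $Q$ is a well-order of type $\beta$, then $V(Q)$ has type $\varphi_\beta(0)$. The normal-form system $\varphi(Q,0)$ of [MM] is a suborder of $V(Q)$.

Fix a linear order $X$. For $x\in V(P+X)$, let $\operatorname{supp}(x)$ be the set of indices from $P$ that occur in $x$. Apply the construction of [FR, Section 2], with $\nu=1$, to $P\mapsto V(P+X)$. Provably in $\mathsf{RCA}_0$ and computably in $X$, it gives a linear order $\Omega$, an embedding $\pi:\Omega\to V(\Omega+X)$, and a function $\operatorname{ht}:\Omega\to\mathbb N$ such that
$$\operatorname{rng}\pi=\{x:\pi(s)<x\text{ for all }s\in\operatorname{supp}(x)\},\tag{2}$$
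$$s\in\operatorname{supp}(\pi(t))\ \Longrightarrow\ s<t\text{ and }\operatorname{ht}(s)<\operatorname{ht}(t).\tag{3}$$
We define $\psi(\varphi_{\Omega+X}0)$ to be this order $\Omega$. The same construction with $\Gamma_{P+X}$ in place of $V(P+X)$ gives the principle of [FKM]; see Definition 2.7 and Proposition 3.1 there.

### Results used

A *signed tree* is a nonempty well-founded subtree of $\mathbb N^{<\omega}$ with nodes labelled $+$ or $-$. A *homomorphism* of signed trees preserves labels and the strict relation $\sqsubset$.

**(F1)** Over $\mathsf{RCA}_0$, FRA is equivalent to the statement that every sequence $(T_n)$ of signed trees has $n<m$ with a homomorphism $T_n\to T_m$ [M1].

**(F2)** $\mathsf{ATR}_0+(\mathrm{Bqo})$ proves FRA ([M2]; see also [F, Theorem 3.3]).

**(F3)** Over $\mathsf{RCA}_0$, if $\varphi(X,0)$ is well-founded for all well-orders $X$, then $\mathsf{ATR}_0$ holds (H. Friedman; see [MM]).

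**(F4)** $\mathsf{ACA}_0$ proves the following standard facts.

- The Kleene–Brouwer order of a well-founded tree is a well-order [Si, V.1.3].
- If $Q$ is a well-order, so is $\omega^Q$ (Girard, Hirst; see [MM]).
- A $\Sigma^1_1$ property of all well-orders holds of some ill-founded linear order [Si, V.1.9].
- If $P$ is a well-order, a jump hierarchy along $\omega\cdot P$ over the parameters computes the result of any given arithmetical recursion along $P$. This is effective transfinite recursion; cf. [Si, VIII.3.15].

Taking $L$ to be a single point shows that (Jump) and (Mod) each imply $\mathsf{ATR}_0$. By (2), $\pi^{-1}$ embeds $V(X)$ into $\Omega$. So (WOP) implies $\mathsf{ATR}_0$ over $\mathsf{RCA}_0$, by (F3).

## 3. FRA implies (Bqo)

Assume FRA. Suppose that $f:[\mathbb N]^{<\omega}\to3$ is eventually constant and that $\bar f(Y)\ne\bar f(Y^-)$ for all $Y$.

Let $S$ be the tree of sequences $\langle(s_0,i_0),\dots,(s_r,i_r)\rangle$ with $\emptyset\ne s_0\sqsubset\dots\sqsubset s_r$ and all $i_q<3$, such that
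$$i_q\ne f(s_q)\quad(q\le r),\qquad i_q\ne i_{q+1}\ \text{ and }\ i_q\ne f(s_{q+1}^-)\quad(q<r).$$
Suppose $S$ had an infinite path, and let $Y=\bigcup_q s_q$. For large $q$, the distinct numbers $i_q,i_{q+1}$ both differ from $\bar f(Y)$ and from $\bar f(Y^-)$. This forces $\bar f(Y)=\bar f(Y^-)$. So $S$ is well-founded. Let $\gamma$ be its Kleene–Brouwer order.

Define three signed well-orders.

- $B_2$ consists of the pairs $(d,\pm)$ with $d\in\gamma+1$, ordered lexicographically. The second coordinate is the sign.
- $B_0$ and $B_1$ are copies of $B_2\cdot\gamma+1$. All signs are $+$ in $B_0$ and $-$ in $B_1$.

Let $P_n$ consist of the tuples $(s,c,i,b)$ where $s$ is a finite set with $\min s=n$, $c\in\gamma$, $i\in3\setminus\{f(s)\}$ and $b\in B_i$. Such a tuple has *block* $(s,c,i)$, *type* $i$, and the sign of $b$. Put $(s',c',i',b')\prec(s,c,i,b)$ if either

- the blocks agree and $b'<b$, or
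- $s\sqsubset s'$ and $c'<c$.

This is a well-founded partial order. Let $T_n$ be its tree of finite descending sequences. Each nonempty sequence gets the sign of its last entry, and the root gets $+$.

By (F1) there is a homomorphism $h:T_n\to T_m$ with $n<m$. We build a descending sequence of *moves* $p_0\succ p_1\succ\cdots$ in $P_n$. The *reply* to $p_j$ is the last entry of $h(\langle p_0,\dots,p_j\rangle)$. The replies descend in $P_m$, and each has the sign of its move.

**Claim.** Suppose a block of type $i$ lies below all previous moves. Then we can make a nonempty finite sequence of moves in it whose last reply has type $i$.

*Proof.* Let $i<2$. First play the top of $B_i$. A reply not of type $i$ must have type $2$, because of its sign. If it is $(t,d,2,b)$, play $(d,b)\in B_2\cdot\gamma$ next. As long as the replies have type $2$, their pairs $(d,b)$ strictly decrease. So our moves descend and the process stops.

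Let $i=2$. First play $(\max(\gamma+1),+)$. After a reply $(t,d,j,b)$ with $j<2$, play $(d,\pm)$ with the sign opposite to that of the previous move. Two consecutive replies of types below $2$ have opposite signs, so they lie in different blocks. Their coordinates $d$ therefore strictly decrease. Again our moves descend and the process stops. ∎

Now play in rounds, starting with $s_0=\{n\}$ and some $i_0\ne f(s_0)$. In round $r$ we have
$$c_r=\langle(s_0,i_0),\dots,(s_r,i_r)\rangle\in S,$$
and we apply the Claim to the block $(s_r,c_r,i_r)$. Let $t_r$ be the first coordinate of the last reply. Then $\min t_r=m>n$ and $f(t_r)\ne i_r$. Put $s_{r+1}=\{n\}\cup t_r$, and choose $i_{r+1}\notin\{i_r,f(s_{r+1})\}$.

We have $s_0\sqsubset s_1$. For $r>0$, the last replies of rounds $r-1$ and $r$ have different types. Hence $t_{r-1}\sqsubset t_r$, and so $s_r\sqsubset s_{r+1}$. Since $s_{r+1}^-=t_r$, we get $c_{r+1}\in S$. Also $c_{r+1}<c_r$ in $\gamma$, so the next block lies below all previous moves.

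The rounds thus produce an infinite path through $S$, a contradiction. ∎

## 4. (Bqo) implies the existence of kernels

Let $L$ be a linear order with a least element and let $\alpha$ be a well-order. A *circuit* over $L,\alpha$ consists of a set $G\subseteq\mathbb N$ of *gates*, a *child* relation on $G$, and a rank $(\beta(g),a(g))\in L\cdot\alpha$ for each gate. We require that children have smaller rank than their parents.

For a cut $I$ of $L$, put $G_I=\{g:a(g)\in I\}$. A *kernel* of $G_I$ is a set $K\subseteq G_I$ such that, for all $g\in G_I$,
$$g\in K\iff\text{no child of $g$ lies in }K.$$

**(Ker)** For every circuit there is a cut $I$ such that $G_I$ has a kernel.

Call functions $c_n$ on the infinite subsets of $\mathbb N$ *uniformly $\Delta^0_2$* if, for some parameter $Z$, one machine computes $c_n(Y)$ from $n$ and $(Z\oplus Y)'$ for all $n,Y$. By the limit lemma, a $\Delta^0_2$ function into $3$ has the form $\bar f$. To define $f(s)$, run the machine for $|s|$ steps on the approximation to the jump given by $s$, with default value $0$.

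The next proof uses a marker argument of a kind familiar from Borel colourings of the shift graph [KST].

**Lemma 3.** Assume (Bqo). If the functions $c_n$ are uniformly $\Delta^0_2$ with values in $\{0,1\}$, then there is an infinite $W$ such that $\lim_k c_n(W^{-k})$ exists for every $n$.

*Proof.* Suppose not. Let $d(Y)$ be the least $n<\min Y$ with $c_n(Y)\ne c_n(Y^-)$, or $\min Y$ if there is none. By assumption, $\liminf_k d(Y^{-k})$ is finite for every $Y$. Define
$$Y\in U\iff d(Y)>d(Y^-)\ \text{ or }\ \big(d(Y)=d(Y^-)\text{ and }c_{d(Y)}(Y)=0\big).$$

The truth value of "$Y^{-k}\in U$" cannot be eventually constant in $k$. If it were, $d(Y^{-k})$ would be eventually monotone, hence eventually equal to some $n$. Then $c_n(Y^{-k})$ would eventually alternate, and so would membership in $U$.

So there is a least $j=j(Y)$ with $Y^{-j}\in U$ and $Y^{-(j+1)}\notin U$. If $j(Y)=0$ then $j(Y^-)>0$. Otherwise $j(Y^-)=j(Y)-1$. Colour $Y$ by $2$ if $j(Y)=0$, and by $j(Y)\bmod2$ otherwise. This $\Delta^0_2$ colouring always gives different colours to $Y$ and $Y^-$, contradicting (Bqo). ∎

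**Proposition 4.** (Bqo) implies (Ker).

*Proof.* Fix a circuit. As in Solovay's work on Ramsey sets [So], we use an infinite set to bound descending sequences. For $Y=\{y_0<y_1<\cdots\}$, let $I_Y$ be the set of $a\in L$ for which there is no infinite sequence
$$a>_La_1>_La_2>_L\cdots\qquad\text{with }a_n\le y_n\text{ (as numbers) for all }n\ge1.$$
Each $I_Y$ is an initial segment of $L$, and $I_{Y^-}\subseteq I_Y$. By König's lemma, "$a\in I_Y$" is $\Sigma^0_1$ in $L\oplus Y$.

Define $t(g,Y)\in\{0,1\}$ by the following recursive program.

- Let $m(g,Y)$ be the numerically least child $g'$ of $g$ such that $g',a(g')<\min Y$ (as numbers) and $t(g',Y)=1$. If there is none, let $m(g,Y)=\min Y$.
- If $a(g)\notin I_Y$, put $t(g,Y)=0$ without making recursive calls. Otherwise put $t(g,Y)=1$ exactly when $m(g,Y)\ne m(g,Y^-)$.

*The program terminates.* Its tree of calls is finitely branching. Suppose there is an infinite branch $(g_n,Y_n)$. Then, for all $n$:

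- $g_{n+1}$ is a child of $g_n$;
- $Y_{n+1}\in\{Y_n,Y_n^-\}$ and $a(g_{n+1})<\min Y_{n+1}$;
- $a(g_n)\in I_{Y_n}$.

Since $\alpha$ is well-ordered, we may pass to a tail and assume that $\beta(g_n)$ is constant. Then the $a(g_n)$ descend in $L$. Writing $Y_0=\{y_0<y_1<\cdots\}$, we have $a(g_n)<\min Y_n\le y_n$ for $n\ge1$. This contradicts $a(g_0)\in I_{Y_0}$.

The functions $t(g,\cdot)$ are therefore uniformly $\Delta^0_2$. Take $W$ from Lemma 3 and put
$$I=\bigcap_kI_{W^{-k}},\qquad K=\{g:\lim_kt(g,W^{-k})=1\}.$$

*$I$ is a cut.* If $(a_n)_{n\ge1}$ witnesses $a\notin I_{W^{-k}}$, then $(a_{n+1})_{n\ge1}$ witnesses $a_1\notin I_{W^{-(k+1)}}$. So $a$ is not least in $L\setminus I$.

*$K$ is a kernel of $G_I$.* If $a(g)\notin I$, then $t(g,W^{-k})=0$ for large $k$. Hence $K\subseteq G_I$. Now let $g\in G_I$.

If $g$ has a child in $K$, then $m(g,W^{-k})$ is eventually equal to the least such child. So $g\notin K$.

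If $g$ has no child in $K$, then $m(g,W^{-k})\to\infty$. So $t(g,W^{-k})=1$ infinitely often. Since the limit exists, $g\in K$. ∎

## 5. Hierarchies and models

**Proposition 5.** (Ker) implies (Jump).

*Proof.* We use a circuit over $5\cdot L,\alpha$, and write its ranks as $(c,i)$ with $c\in L\cdot\alpha$ and $i<5$. For all such $c$, all numbers $m,n$ and all binary strings $\sigma$, it has the following gates.

| Gate | Rank | Children |
|---|---|---|
| $A_{c,m}$ | $(c,0)$ | $E_{d,n}$ if $m=\langle d,n\rangle$ with $d<c$; otherwise none |
| $B_{c,m}$ | $(c,1)$ | $A_{c,m}$ |
| $C_{c,\sigma}$ | $(c,2)$ | all $A_{c,m}$ with $\sigma(m)=1$ and all $B_{c,m}$ with $\sigma(m)=0$ |
| $D_{c,n}$ | $(c,3)$ | all $C_{c,\sigma}$ such that $\Phi_n^{Z\oplus\sigma}(n)$ halts |
| $E_{c,n}$ | $(c,4)$ | $D_{c,n}$ |

Every cut of $5\cdot L$ is $5\cdot I$ for a cut $I$ of $L$. Take such a cut with a kernel $K$, and put $H_c=\{n:E_{c,n}\in K\}$ for $c\in I\cdot\alpha$. For these $c$, the kernel condition gives in turn
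$$A_{c,m}\in K\iff m\notin H_{<c},\qquad C_{c,\sigma}\in K\iff\sigma\sqsubset H_{<c},\qquad E_{c,n}\in K\iff n\in(Z\oplus H_{<c})'.$$
So $H$ is a jump hierarchy. ∎

**Proposition 6.** (Jump) implies (Mod).

*Proof.* We may assume that $Z$ computes $L$ and $\alpha$. Apply (Jump) to $Z$, $\omega\cdot L$ and $\alpha^*=(\alpha+1)\cdot\omega$. The resulting cut has the form $J=\omega\cdot I$ for a nonempty cut $I$ of $L$. Let $H$ be the hierarchy along $J\cdot\alpha^*$, and let $\mathcal M$ consist of the sets computable from some $H_c$. There is no last level, so $\mathcal M$ is an $\omega$-model of $\mathsf{ACA}_0$ containing $Z$.

Let $e_0$ be an index of a machine that always halts. Then $\langle d,e_0\rangle\in H_{<c}$ holds exactly when $d$ is a level below $c$. Taking $c$ above the first copy of $J$ shows that $J,I\in\mathcal M$.

Next, $J$ is well-founded in $\mathcal M$. This is a case of the Friedman–Steel theorem on descending sequences of jumps [St]; we give a direct proof in the style of Yablo's paradox. Suppose $H_{c^*}$ computes a descending sequence $p$ in $J$. Choose $\beta\in\alpha^*$ whose copy of $J$ lies above $c^*$, and put $c_n=(\beta,p(n))$.

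By the recursion theorem there is an index $e$ that behaves as follows on an oracle $Z\oplus O$. It computes the sequence $(c_m)$ from column $c^*$ of $O$. It halts if it finds $m$ with $\langle c_m,e_0\rangle\in O$ and $\langle c_m,e\rangle\notin O$. Taking $O=H_{<c_n}$ gives
$$e\in H_{c_n}\iff\exists m>n\ \ e\notin H_{c_m}.$$
Hence $e\notin H_{c_n}$ for some $n$. But then $e\in H_{c_m}$ for all $m>n$, which contradicts the equivalence at $n+1$.

Thus $I$ and $J\cdot\alpha$ are well-orders in $\mathcal M$. Given $Y\in\mathcal M$, choose a copy of $J\cdot\alpha$ inside $J\cdot\alpha^*$ above a level that computes $Y$. This copy is bounded, so the part of $H$ up to its end belongs to $\mathcal M$. Effective transfinite recursion in $\mathcal M$ now yields a jump hierarchy along $J\cdot\alpha$ over $Y$, each level of which is uniformly many-one reducible to the corresponding level of $H$. ∎

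## 6. (Mod) implies (Ram)

Assume (Mod), and hence $\mathsf{ATR}_0$. Let $f:[\mathbb N]^{<\omega}\to k$ be eventually constant. Write $sn$ for $s\cup\{n\}$ when $n$ exceeds all elements of $s$. "Almost all" means "all but finitely many".

We iterate the following construction, in the spirit of Avigad's proof of the open Ramsey theorem [A]. Suppose we have a countable family of infinite sets, linearly ordered by almost inclusion, and countably many further sets $N_j$. Uniformly arithmetically, we can find an infinite set that is almost contained in each member of the family and is *cohesive* for the $N_j$. This means that it is almost contained in, or almost disjoint from, each $N_j$. To find it, successively adjoin $N_j$ or its complement while keeping all finite intersections infinite, and then diagonalize.

**Step 1: ranks.** Let $L$ be a linear order with a greatest element $\infty$. A *ranking into $L$* consists of a map $r:[\mathbb N]^{<\omega}\to L$ and an infinite set $A$ such that, for all $s$:

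(a) if $p<r(s)$, then almost all $n\in A$ satisfy $f(sn)=f(s)$ and $r(sn)\ge p$;

(b) if $r(s)<\infty$, then almost all $n\in A$ satisfy $f(sn)\ne f(s)$ or $r(sn)<r(s)$.

If $L$ is a well-order, a ranking exists by recursion on $p<\infty$. At stage $p$, put
$$N_s=\{n:f(sn)=f(s)\text{ and $sn$ has not received a rank below }p\}.$$
Choose an infinite $A_p$ that is almost contained in all earlier $A_q$ and cohesive for the $N_s$. Give rank $p$ to each unranked $s$ for which $A_p\cap N_s$ is finite. At the end, give rank $\infty$ to the remaining $s$, and take $A$ almost contained in every $A_p$. Then (a) and (b) hold by construction.

The existence of a ranking into $1+P+1$ is a $\Sigma^1_1$ property of $P$. By (F4), we can therefore fix a ranking $(r,A)$ into an ill-founded order $L=1+P+1$.

Call $sn$ a *change point* if $f(sn)\neq f(s)$. The tree of finite $\sqsubset$-chains of change points is well-founded, since $f$ is eventually constant. Let $\alpha$ be its Kleene–Brouwer order. Let $o(s)\in\alpha$ be the chain of all change points $t\sqsubseteq s$. Then $o(sn)<o(s)$ if $sn$ is a change point, and $o(sn)=o(s)$ otherwise.

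**Step 2: values.** Apply (Mod) to $L$, $\alpha$ and a set that codes $f,r,A$ and a descending sequence in $L$. We obtain $\mathcal M$ and a cut $I$ with $\infty\notin I$. Call $s$ *stable* if $r(s)\notin I$. For unstable $s$, put $\rho(s)=(o(s),r(s))\in I\cdot\alpha$. Call $n$ *good* for $s$ if one of the following holds:

- $s$ and $sn$ are stable and $f(sn)=f(s)$;
- $s$ is unstable, and either $sn$ is stable or $\rho(sn)<\rho(s)$.

For each $s$, almost all $n\in A$ are good. For unstable $s$ this follows from (b). For stable $s$, apply (a) to some $p<r(s)$ outside $I$, which exists because $I$ is a cut.

Work in $\mathcal M$. Put $v(s)=f(s)$ for stable $s$, and extend $v$ by recursion on $c\in I\cdot\alpha$. At stage $c$, choose an infinite $B_c$ that is almost contained in $A$ and in all earlier $B_d$, and is cohesive for all the sets
$$\{n:v(sn)\text{ is already defined and equals }i\}.$$
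If $\rho(s)=c$, then $v(sn)$ is already defined for every good $n$. So it takes a single value for almost all $n\in B_c$. Let $v(s)$ be that value.

Take $B$ almost contained in $A$ and in all $B_c$. For each $s$, almost all $n\in B$ are good for $s$ and satisfy $v(sn)=v(s)$. So we can choose $W=\{w_0<w_1<\cdots\}\in\mathcal M$ such that each $w_j$ has these two properties for all $s\subseteq\{w_0,\dots,w_{j-1}\}$.

Let $Y\subseteq W$ be cofinite. Then $Y\in\mathcal M$, and all initial segments $s$ of $Y$ satisfy $v(s)=v(\emptyset)$. Since $I\cdot\alpha$ is well-founded in $\mathcal M$, one of these segments is stable, and then so are all later ones. Hence $\bar f(Y)=v(\emptyset)$. This proves (Ram). ∎

Clearly (Ram) implies (Bqo), by comparing $W$ with $W^-$.

## 7. (Mod) implies (WOP)

The following lemma is the classical Feferman–Schütte well-ordering argument; compare [MM]. We include it because we need it uniformly in $Q$.

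**Lemma 7.** Let $Q$ be a well-order. If there is a jump hierarchy along $\omega^Q$ over every set, then $V(Q)$ is well-founded.

*Proof.* Suppose there is a descending sequence in $V(Q)$. Let $H$ be a hierarchy along $\omega^Q$ over a set that computes this sequence and $Q$. Adjoin a top element to $\omega^Q$, also written $\omega^Q$. For $0<\lambda\le\omega^Q$, put
$$\mathcal W_\lambda=\{x\in V(Q):\text{no $H_\delta$ with $\delta<\lambda$ computes a descending sequence below }x\}.$$
Each $\mathcal W_\lambda$ is an initial segment, and it contains $x$ whenever it contains all $y<x$. It is also closed under addition. Indeed, a descending sequence below $x+y$ either falls below $x$ or has the form $x+y_n$, with $(y_n)$ descending below $y$.

Call $\lambda$ *$q$-closed* if $\delta+\omega^q<\lambda$ for all $\delta<\lambda$. We show by arithmetical induction on $q\in Q$ that $\mathcal W_\lambda$ is closed under $\varphi_q$ whenever $\lambda$ is $q$-closed.

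Let $x\in\mathcal W_\lambda$ and $\delta<\lambda$, and put $\mu=\delta+\omega^q<\lambda$. Since $\delta$ is arbitrary, it suffices to show $\varphi_q(x)\in\mathcal W_\mu$. For $p<q$ the element $\mu$ is $p$-closed, so $\mathcal W_\mu$ is closed under $\varphi_p$. Also, $\mathcal W_\mu$ is computable from $H_{\mu+n}$ for a fixed finite $n$, and $\mu+n<\lambda$.

Suppose $\varphi_q(x)\notin\mathcal W_\mu$. As $x\in\mathcal W_\lambda$, there is a least $y\le x$ with $\varphi_q(y)\notin\mathcal W_\mu$. We show by induction on term length that every $z<\varphi_q(y)$ lies in $\mathcal W_\mu$. Sums are covered by closure under addition. For $z=\varphi_p(u)$, use (1):

- If $p<q$, then $u<\varphi_q(y)$. So $u\in\mathcal W_\mu$, and hence $z\in\mathcal W_\mu$.
- If $p=q$, then $u<y$, and the minimality of $y$ applies.
- If $p>q$, then $z\le y\in\mathcal W_\lambda\subseteq\mathcal W_\mu$.

It follows that $\varphi_q(y)\in\mathcal W_\mu$, a contradiction. This completes the induction on $q$.

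The top element $\lambda=\omega^Q$ is $q$-closed for every $q$. So $\mathcal W_\lambda$ contains all terms, contrary to the choice of $H$. ∎

Now assume (Mod). Let $X$ be a well-order, and suppose that $\Omega=\psi(\varphi_{\Omega+X}0)$ has a descending sequence. Apply (Mod) to $L=\omega^\Omega$, $\alpha=\omega^X$, and a set coding $X$ and that sequence. Work in the resulting model, where $L$ has a well-founded cut $J$.

Put $I=\{s\in\Omega:\omega^s\in J\}$. Then $I$ is a well-founded initial segment of $\Omega$, and $J\subseteq\omega^I$. Since $\omega^I$ is well-founded and $J$ is a cut, we have $J=\omega^I$. It follows that $I$ is a cut: if $s$ were least outside $I$, then $\omega^s$ would be least outside $J$. Moreover $J\cdot\alpha\cong\omega^{I+X}$. So Lemma 7 shows that $V(I+X)$ is well-founded in the model.

The descending sequence gives $I\ne\Omega$. Consider
$$D=\{s\in\Omega\setminus I:\operatorname{supp}(\pi(s))\subseteq I\}.$$
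Given $t\notin I$, choose $s\le t$ outside $I$ with $\operatorname{ht}(s)$ minimal. By (3), $s\in D$. Thus $D$ is coinitial in $\Omega\setminus I$, so it is nonempty and has no least element. But $\pi$ embeds $D$ into $V(I+X)$, a contradiction. ∎

## 8. (WOP) implies (Ker)

This section uses Schütte's search trees, predicative cut elimination, and a simple form of Buchholz's operator control [B]. The same methods underlie [FKM].

Assume (WOP), and hence $\mathsf{ATR}_0$. Fix a circuit over $L,\alpha$, and let $0$ be the least element of $L$. Suppose that there is no cut $I$ for which $G_I$ has a kernel.

### 8.1 The search tree

The *formulas* are $g$ and $\neg g$ for gates $g$, and $P_a$ for $a\in L\cup\{\infty\}$, where $\infty$ is a new top element. Read $g$ as "$g\in K$" and $P_a$ as "$a\in I$". A *state* $(k;\Delta)$ consists of $k\in L$ and a finite set $\Delta$ of formulas. Read it as "if $k\in I$, then some formula of $\Delta$ holds".

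Write $k\vee a$ for the maximum in $L$. Each of the following rules has conclusion $(k;\Delta)$.

| Rule | Condition | Premises |
|---|---|---|
| Ax | $P_a\in\Delta$ for some $a\le k$ | none |
| Prog$_a$ | $P_a\in\Delta$ | $(k;\Delta,P_b)$ for all $b<a$ |
| Split$_a$ | $a\in L$ | $(k;\Delta,P_a)$ and $(k\vee a;\Delta)$ |
| In$_g$ | $g\in\Delta$ | $(k\vee a(g');\Delta,\neg g')$ for all children $g'$ of $g$ |
| Out$_{g,g'}$ | $\neg g\in\Delta$, $g'$ is a child of $g$, and $a(g')\le k$ | $(k;\Delta,g')$ |
| Cut$_g$ | $a(g)\le k$ | $(k;\Delta,g)$ and $(k;\Delta,\neg g)$ |

List the rules other than Ax so that each occurs infinitely often. Build a tree of states with root $(0;P_\infty)$. A node is a leaf if Ax applies or if $\Delta$ contains some $g$ together with $\neg g$. Any other node of depth $n$ has as its successors the premises of the $n$-th rule, if that rule applies, and a copy of itself otherwise. At every node, each gate $g$ occurring in $\Delta$ satisfies $a(g)\le k$.

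Suppose the tree has an infinite branch $(k_n;\Delta_n)$. Put
$$\Delta^*=\bigcup_n\Delta_n,\qquad I=\{a:\exists n\ a\le k_n\},\qquad K=\{g:\neg g\in\Delta^*\}\subseteq G_I.$$
Since Split is applied and Ax never applies, an element $a\in L$ lies outside $I$ exactly when $P_a\in\Delta^*$. By Prog, $I$ is a cut.

If $g\in K$ and $g'\in G_I$ is a child of $g$, then Out gives $g'\in\Delta^*$, so $g'\notin K$. If $g\in G_I\setminus K$, then Cut gives $g\in\Delta^*$, and In gives a child of $g$ in $K$. So $K$ is a kernel, contrary to assumption.

The tree is therefore well-founded. Let $S$ be its Kleene–Brouwer order, and put
$$X=\alpha+S+\{\top\},\qquad\Omega=\psi(\varphi_{\Omega+X}0),\qquad Q=\Omega+X.$$
By (WOP), $Q$ is a well-order. So are $\omega^Q$ and, by Lemma 7, $V(Q)$.

By recursion along $\Omega$, map each element to the least element of $L$ outside the image of its predecessors. If this failed at some stage, the image so far would be a well-founded cut $I$. Recursion along $I\cdot\alpha$ would then give a kernel of $G_I$. So the recursion succeeds, and **we identify $\Omega$ with an initial segment of $L$**.

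### 8.2 Controlled derivations

Let $k\in\Omega$. Call $q\in Q$ *$k$-controlled* if $q\le k$ or $q\in X$. Call a term of $V(Q)$ $k$-controlled if all its indices are. For a gate $g$ with $a(g)\in\Omega$, put
$$|g|=\omega^{\beta(g)}+\omega^{a(g)}\in\omega^Q.$$
If $g'$ is a child of $g$ and both values are defined, then $|g'|<|g|$.

For $k\in\Omega$ and $\rho\in\omega^Q$, define $k\vdash^h_\rho\Delta$ by recursion on $h\in V(Q)$. It holds if $h$ is $k$-controlled and some rule with conclusion $(k;\Delta)$ satisfies both of the following:

- every premise $(k';\Delta')$ **with $k'\in\Omega$** has $k'\vdash^{h'}_\rho\Delta'$ for some $h'<h$;
- if the rule is Cut$_g$, then $|g|<\rho$.

This relation is a set by $\mathsf{ATR}_0$, so the inductions below are arithmetical.

Induction on $h$ gives *weakening*: we may enlarge $k$ within $\Omega$, and enlarge $h$, $\rho$ and $\Delta$, provided the new height is controlled by the new $k$. The same premises are required after weakening, since $k\vee a\in\Omega$ is equivalent to $a\in\Omega$.

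**Lemma 8.** We have $0\vdash^h_{\omega^\top}P_\infty$ for some $h$.

*Proof.* Put $\tau(g)=\varphi_{\beta(g)}(0)+\varphi_{a(g)}(0)$. We first show, by induction on $|g|$, that
$$k\vdash_0^{\tau(g)}g,\neg g\qquad\text{whenever }a(g)\le k\in\Omega.\tag{4}$$
Let $g'$ be a child of $g$ with $a(g')\in\Omega$. The induction hypothesis, weakening and Out$_{g,g'}$ give
$$k\vee a(g')\vdash_0^{\tau(g')+\varphi_0(0)}g,\neg g,\neg g'.$$
This height is below $\tau(g)$, so In$_g$ yields (4).

Now induction on $x\in S$ shows that $k\vdash^{\varphi_x(0)}_{\omega^\top}\Delta$ whenever the node $x$ carries a state $(k;\Delta)$ with $k\in\Omega$. At the leaves, use Ax or (4), noting that $\tau(g)<\varphi_x(0)$. At other nodes, use the rule applied there or weakening, noting that $|g|<\omega^\top$. The root gives the lemma. ∎

**Lemma 9.**

(a) If $k\vdash^h_\rho\Delta,g$ and $g'$ is a child of $g$ with $a(g')\le k$, then $k\vdash^h_\rho\Delta,\neg g'$.

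(b) If $|g|\le\rho$, $k\vdash^{h_0}_\rho\Delta,g$ and $k\vdash^{h_1}_\rho\Delta,\neg g$, then $k\vdash_\rho^{h_0+h_1}\Delta$.

(c) If $q$ is $k$-controlled and $k\vdash^h_{\rho+\omega^q}\Delta$, then $k\vdash_\rho^{\varphi_q(h)}\Delta$.

*Proof.* (a) Use induction on $h$. If the last rule is In$_g$, apply the induction hypothesis to its premise for $g'$, and weaken. Otherwise apply the induction hypothesis to the premises and repeat the rule.

(b) Use induction on $h_1$, weakening the first derivation as needed. If the second derivation does not end with a rule Out$_{g,g'}$, apply the induction hypothesis to its premises and repeat the rule.

If it does, then $a(g')\le k$ and $k\vdash^{h'}_\rho\Delta,\neg g,g'$ for some $h'<h_1$. The induction hypothesis gives $k\vdash_\rho^{h_0+h'}\Delta,g'$. Part (a) gives $k\vdash^{h_0}_\rho\Delta,\neg g'$. Since $|g'|<|g|\le\rho$, we conclude by Cut$_{g'}$.

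(c) Use main induction on $q$ and side induction on $h$. Unless the last rule is Cut$_g$ with $|g|\ge\rho$, apply the side hypothesis to the premises and repeat the rule.

In the remaining case $\rho\le|g|<\rho+\omega^q$, so
$$|g|=\rho+\omega^{q_1}+\dots+\omega^{q_n}\qquad\text{with }0\le n\le2,\quad q>q_1\ge\dots\ge q_n.$$
Each $q_i$ is $\beta(g)$ or $a(g)$, and is therefore $k$-controlled. Let $h_0,h_1<h$ be the heights of the premises. The side hypothesis, weakening and (b) give $k\vdash^{u}_{|g|}\Delta$, where
$$u=\varphi_q(h_0)+\varphi_q(h_1)<\varphi_q(h).$$
Applying the main hypothesis $n$ times gives $k\vdash^{u'}_\rho\Delta$ with $u'=\varphi_{q_1}(\cdots\varphi_{q_n}(u)\cdots)$. By (1), $u'<\varphi_q(h)$, so weakening finishes the proof. ∎

Lemmas 8 and 9(c) give
$$0\vdash^h_0P_\infty\quad\text{for some }h.\tag{5}$$

### 8.3 Collapsing

Let $k\in\Omega$ and let $h$ be $k$-controlled. Every $s$ in the support of $\pi(k)+\varphi_0(h)$ satisfies $s\le k$. Hence $\pi(s)\le\pi(k)<\pi(k)+\varphi_0(h)$. By (2), we may define
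$$k*h=\pi^{-1}\big(\pi(k)+\varphi_0(h)\big)\in\Omega.$$
The terms below $\varphi_0(h)$ are closed under addition. So for $h',h''<h$ we have
$$k<k*h,\qquad k*h'<k*h,\qquad(k*h')*h''<k*h,\tag{6}$$
whenever these expressions are defined.

**Lemma 10.** If $\Delta$ contains only formulas $P_a$ and $k\vdash^h_0\Delta$, then $a\le k*h$ for some $P_a\in\Delta$.

*Proof.* Use induction on $h$. Suppose that $a>k*h$ for all $P_a\in\Delta$. By (6) the last rule is not Ax, so it is Prog or Split.

If it is Prog$_a$, then $b=k*h$ lies below $a$. So $k\vdash_0^{h'}\Delta,P_b$ for some $h'<h$. All indices of formulas in $\Delta,P_b$ exceed $k*h'$, which contradicts the induction hypothesis.

If it is Split$_a$, let $h'<h$ be the height of the first premise. The induction hypothesis forces $a\le k'$, where $k'=k*h'$. Hence $k\vee a\le k'$. In particular $k\vee a\in\Omega$, so the second premise is derivable with some height $h''<h$. Weakening gives $k'\vdash^{h''}_0\Delta$. By the induction hypothesis and (6), some $P_b\in\Delta$ has $b\le k'*h''<k*h$, a contradiction. ∎

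Applied to (5), Lemma 10 gives $\infty\le0*h\in L$, which is absurd. This proves (Ker). ∎

## 9. Proofs of the main results

*Proof of Theorem 1.* Sections 4–8 show that (Bqo), (Ker), (Jump), (Mod), (Ram) and (WOP) are equivalent. By Section 3, FRA implies them. Conversely, they imply $\mathsf{ATR}_0$, and hence FRA by (F2).

Over $\mathsf{RCA}_0$, FRA implies $\mathsf{ATR}_0$ by [Sh, FM], and (WOP) implies $\mathsf{ATR}_0$ by Section 2. So these two statements are already equivalent over $\mathsf{RCA}_0$. ∎

*Proof of Corollary 2.* (a) The transfinite leftmost path principle [T] says the following. For every ill-founded tree $T$ and well-order $\alpha$, there is a path $f$ such that no path that is $\Sigma_\alpha$ in $T\oplus f$ lies to the left of $f$.

Apply (Mod) to $1+\mathrm{KB}(T)$, to $\alpha$, and to a set coding $T$ and one of its paths. In the model $\mathcal M$, a node lies outside the well-founded cut $I$ exactly when some path passes through it or to its left. Start at the root and always take the least child outside $I$. This gives a path $f$ that is leftmost in $\mathcal M$. Since $I\neq\emptyset$, the model admits arithmetical recursion along $\alpha$. So it contains every path that is $\Sigma_\alpha$ in $T\oplus f$, and $f$ is as required.

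In particular, the arithmetical leftmost path principle holds. By [F, Corollary 2.2 and Proposition 2.3], it implies that every set lies in an $\omega$-model of $\Pi^1_\infty\text{-}\mathsf{TI}_0$. By Gödel's second incompleteness theorem, that theory cannot prove FRA. It contains $\mathsf{ATR}_0$ by [Si, VII.2.19].

(b) Assume $\Pi^1_1\text{-}\mathsf{CA}_0^\Gamma$. By [F, Proposition 2.1], for any given set there are $\omega$-models $\mathcal M_0\in\mathcal M_1$ such that $\mathcal M_0$ contains the set and
$$\mathcal M_1\models\mathsf{ATR}_0+\text{“$\mathcal M_0$ is a $\beta$-model”}.$$
Let $Z,L,\alpha$ be an instance of (Jump) in $\mathcal M_0$. The two models agree on the well-foundedness of orders in $\mathcal M_0$. So in $\mathcal M_1$ the order $\alpha$ is well-founded, and the well-founded part $I$ of $L$ exists, being arithmetical in $\mathcal M_0$. Hence $\mathcal M_1$ contains a jump hierarchy along $I\cdot\alpha$ over $Z$.

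The existence of a cut with such a hierarchy is $\Sigma^1_1$ in $Z,L,\alpha$, so it also holds in $\mathcal M_0$. Thus $\mathcal M_0$ satisfies $\mathsf{ACA}_0+(\mathrm{Jump})$, and hence FRA. Strictness follows from Gödel's theorem, Theorem 1 and [FKM, Theorem 1.2]. ∎
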